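\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{defi}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Fuchsian foliations and bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F75, 32M15, 32Q30}

\keywords{Holomorphic foliation, projective structure, Poincar\'e metric, bounded symmetric domain, natural boundary}

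\begin{abstract}
We study the holomorphic foliations by curves on compact K\"ahler manifolds for which the Fuchsian uniformizations of the leaves form a holomorphic foliated projective structure. We assume that, away from an analytic subset, the leafwise Poincar\'e metric is real-analytic, with curvature of polynomial growth. We prove that such a foliation, in any dimension and with any singularities, develops into the foliation by minimal disks of an irreducible bounded symmetric domain, through an equivariant and generically submersive holomorphic map. All these domains occur. As a consequence, we determine the foliated projective structures along regular foliations that have an analytic natural boundary.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic leaf of a holomorphic foliation by curves carries a preferred projective structure, given by its uniformization by the disk. The foliation will be called \emph{Fuchsian} when these structures depend holomorphically on the leaf, that is, when they form a \emph{foliated projective structure} in the sense of Deroin and Guillot~\cite{DG1}. The leaves are then uniformized by the solutions of a single holomorphic differential equation and, as for Halphen's system, these solutions are defined in round disks. It is pointed out in the introduction of~\cite{DG1} that this should be exceptional. The purpose of this article is to find where such foliations come from.

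On surfaces, the basic examples are those of the quotients of the bidisk. Their place in the classification of foliations was established by Brunella and McQuillan~\cite{Br03, McQ}. By~\cite{DG1}, they are the only regular foliations on surfaces of general type, other than fibrations, that admit a foliated projective structure, a fact on which Zhao's work on birational Kleinian groups relies~\cite{Zhao}. In higher dimensions, Deroin and Guillot found obstructions to the existence of uniformizable structures, and described one more family, the complex geodesic foliations of the quotients of the ball~\cite{DG2}.

Both families belong to a larger one. An irreducible bounded symmetric domain~$D$ contains distinguished totally geodesic disks, the \emph{minimal} ones. Their tangent lines form a manifold $\C\subset\mathbf{P}(TD)$, foliated by the lifts of the disks, and the quotients of~$\C$ by lattices give Fuchsian foliations (Section~\ref{sec:model}).

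Our main result, Theorem~\ref{thm:main}, is a converse. We say that a Fuchsian foliation on a compact K\"ahler manifold~$M$ is \emph{tame} if, outside some analytic subset~$\Sigma$, its Poincar\'e metric is real-analytic and has curvature of polynomial growth. We prove that \emph{for every tame Fuchsian foliation there are an irreducible bounded symmetric domain~$D$, a Zariski dense representation of $\pi_1(M\setminus\Sigma)$ in~$\Aut(D)$, and an equivariant, generically submersive holomorphic map
\[\Psi:\widetilde{M\setminus\Sigma}\longrightarrow\C\]
that sends the leaves to the minimal disks by local isometries.} Nothing is assumed about the dimension of~$M$, its fundamental group, the singularities of the foliation or the positivity of its canonical bundle. The domain, which may have any rank and may be one of the two exceptional ones, is recovered from a structure that is given only along curves. This contrasts with the characterizations of locally symmetric varieties that start from a K\"ahler--Einstein metric and a holomorphic tensor on the whole manifold, like that of~\cite{CD}.

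For regular foliations, the roundness of the disks need not be assumed. In Theorem~\ref{thm:regular} we prove that \emph{a foliated projective structure along a regular foliation on a compact K\"ahler manifold has an analytic natural boundary if and only if it is induced by the minimal disks of a bounded symmetric domain.} In particular, this never happens on a simply connected manifold. We also obtain a characterization of the compact quotients of~$\C$ (Corollary~\ref{cor:unif}).

The proof of Theorem~\ref{thm:main} has three parts. In Section~\ref{sec:curv} we show that the curvature of the family of disks is forced into a single algebraic type. This endows the local leaf spaces of its kernel, a foliation which need not be holomorphic, with a pseudo-Riemannian metric. In Section~\ref{sec:fixed} we prove a theorem of the fixed part along the leaves of this kernel, and deduce that the metric is locally symmetric. In Section~\ref{sec:period} we recognize the Lie algebra of~$\Aut(D)$ in this symmetric space, construct~$\Psi$ where the curvature has maximal rank, and extend it.

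Several ideas are borrowed. Proving local symmetry by showing that invariant tensors vanish is the method of Kanai and of Benoist, Foulon and Labourie for Anosov flows~\cite{Kanai, BFL}. Section~\ref{sec:fixed} combines Griffiths's proof of the theorem of the fixed part~\cite{Gr} with the curvature computation of Bedford and Burns for Monge--Amp\`ere foliations~\cite{BB}. The extension of~$\Psi$ uses Calabi's polarization of K\"ahler potentials~\cite{Calabi}. The manifold~$\C$ and the kernel of its curvature form are central in Mok's work on metric rigidity~\cite{Mok}.

Some questions remain outside the reach of these methods. We do not know if every Fuchsian foliation is tame, and we do not classify the uniformizable structures whose natural boundaries are not analytic. We assume familiarity with foliated projective structures~\cite{DG1} and with bounded symmetric domains~\cite{Mok, Wolf72}.

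\section{Definitions and examples}

Throughout, $M$ is a compact connected K\"ahler manifold of dimension~$n$, with K\"ahler form~$\eta$, and $\F$ is a singular holomorphic foliation by curves on~$M$. We write $dd^c=i\partial\overline{\partial}$.

\subsection{Fuchsian foliations}

A foliated projective structure is given by holomorphic charts $(t,z)\in\mathbf{C}^{n-1}\times\mathbf{C}$ in which the plaques are the levels of~$t$, with changes of coordinates that are M\"obius transformations in~$z$.

We take the leaves of~$\F$ in Brunella's sense~\cite{Br10}. They are obtained from the leaves in $M\setminus\mathrm{Sing}(\F)$ by filling in some punctures, possibly with orbifold points; for a regular foliation they are the usual ones. Write the leafwise Poincar\'e metric as $\lambda|dz|^2$. Brunella's theorem~\cite[Section~6]{Br10} states that, if some leaf is hyperbolic, the curvature
\[\omega=dd^c\log\lambda\]
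of the induced metric on~$K_\F$ is a closed positive current on~$M$.

\begin{defi}\label{def:tame}
The foliation~$\F$ is \emph{Fuchsian} if there is a proper closed analytic subset $\Sigma\supset\mathrm{Sing}(\F)$ such that the leaves that meet $M^*=M\setminus\Sigma$ are hyperbolic, and their uniformizations define a holomorphic foliated projective structure on~$M^*$. It is \emph{tame} if $\Sigma$ can be chosen so that $\lambda$ is real-analytic on~$M^*$ and, on~$M^*$,
\begin{equation}\label{eq:growth}
\omega\leq C\,\mathrm{dist}(\cdot,\Sigma)^{-N}\eta
\end{equation}
for some constants $C$ and~$N$. The last condition is void if $\Sigma$ is empty.
\end{defi}

\subsection{The foliation by minimal disks}\label{sec:model}

The facts recalled here may be found in~\cite{Mok, Wolf72}. Let $D$ be an irreducible bounded symmetric domain, $G$ the identity component of~$\Aut(D)$ and $\g$ its Lie algebra. We identify a point of~$D$ with the central element~$Z$ of its isotropy algebra for which $\ad Z$ is the complex structure of the tangent space. Let $\check D\subset\mathbf{P}(V)$ be the compact dual of~$D$, in its minimal equivariant embedding. There is a non-degenerate $\g$-invariant Hermitian form~$H$ on~$V$, and $D$ is a connected component of $\{x\in\check D\mid H(x,x)\neq0\}$.

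Any two points of~$\check D$ are joined by a chain of lines. The pairs $p=(x_p,\ell_p)$, formed by a line $\ell_p\subset\check D$ and a point $x_p\in\ell_p$, make up a flag manifold $\check\C\subset\mathbf{P}(T\check D)$ of~$G_\mathbf{C}$. It carries the foliation~$\F_D$ along whose leaves $\ell_p$ is constant. Let $\C$ be the part of~$\check\C$ above~$D$, and let $m$ be the dimension of the fibers of $\C\to D$. The manifold~$\C$ is a single $G$-orbit, and consists of the lines of $T^{1,0}D$ that are spanned by a long root vector of~$\g_\mathbf{C}$. A line of~$\check D$ that meets~$D$ does so along a round, totally geodesic disk, called a \emph{minimal disk}. We normalize the invariant K\"ahler form~$\kappa$ of~$D$ so that these disks have curvature~$-1$.

A point of~$\C$ determines an orthogonal decomposition
\begin{equation}\label{eq:decomp}
\g=\s\oplus\h\oplus\m,
\end{equation}
where $\s\simeq\mathfrak{sl}(2,\mathbf{R})$ is generated by the transvections of the minimal disk and $\h$ is its centralizer. The subspace $\s\oplus\m$ generates~$\g$, since the subalgebra it generates is an ideal. The decomposition, and the component of~$Z$ in~$\h$, are constant along the leaves.

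For $p,q\in\check\C$, let $f(z)$ and $f'(w)$ be lifts to~$V$ of parametrizations of $\ell_p$ and~$\ell_q$ near $x_p$ and~$x_q$. Extend $H$ to~$\wedge^2V$, and set
\begin{equation}\label{eq:kernel}
\Lambda(p,q)=-4\,\frac{H(f\wedge\partial_zf,\,f'\wedge\partial_wf')}{H(f,f')^2}\,dz\,d\overline{w}.
\end{equation}
This $G$-invariant kernel is rational in $(p,\overline{q})$, and $\Lambda(p,p)$ is, on~$\C$, the Poincar\'e metric of the minimal disks. On every open $G$-orbit of~$\check\C$, the expression $|\Lambda(p,p)|$ defines an invariant metric along~$\F_D$. We denote by~$\omega_D$ the curvature of the dual metric.

\begin{lemma}\label{lem:separate}
The polar divisor of $\Lambda(p,\cdot)$ is twice the divisor $\{q\mid H(x_p,x_q)=0\}$. If $\Lambda(p,\cdot)$ and $\Lambda(p',\cdot)$ are proportional, then $p=p'$.
\end{lemma}

\begin{proof}
The lines of~$\check D$ span an irreducible submodule of~$\wedge^2V$, on which $H$ is non-zero, hence non-degenerate. The numerator of~\eqref{eq:kernel} thus does not vanish identically in~$q$, and its divisor is a union of leaves. The components of the divisor of the denominator are preimages of hypersurfaces of~$\check D$. None is a union of leaves, for a hypersurface cannot contain all the lines that meet it. There is therefore no cancellation. The poles determine~$x_p$, and the zeros determine~$\ell_p$.
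\end{proof}

Besides~$D$, there is at most one $G$-orbit $D^-\subset\check D$ whose isotropy groups are maximal compact subgroups. It exists when $D$ is of tube type, and is then the opposite tube. The closures of $D$ and~$D^-$ meet along the Shilov boundary, which contains no germ of holomorphic curve~\cite{Wolf72}. For the other domains, we set $D^-=\emptyset$.

\begin{lemma}\label{lem:orbits}
We have $\dim\m=4m$. The form~$\omega_D$ has rank $2m+1$ on every open orbit, and on~$\C$ its kernel is the image of~$\h$. If $p$ belongs to an open orbit on which $\omega_D\geq0$, then $x_p\in D\cup D^-$.
\end{lemma}

\begin{proof}
The isotropy algebra of a point~$p$ of an open orbit contains a compact Cartan subalgebra of~$\g$~\cite[Section~4]{Wolf69}. The point~$x_p$ assigns to each root a degree in $\{-1,0,1\}$, the roots of degree one being those of~$T_{x_p}\check D$. Let $\gamma$ be the long root tangent to~$\ell_p$. The roots~$\beta$ of~$T_p\check\C$ are those of degree one, which satisfy $\langle\beta,\gamma\rangle\geq0$, and the $m$ roots of degree zero with $\langle\beta,\gamma\rangle<0$. The reflection in~$\gamma$ exchanges the latter with the roots of degree one, other than~$\gamma$, that are not orthogonal to~$\gamma$. Hence $4m+2$ roots are not orthogonal to~$\gamma$, and $2m+1$ of them occur in~$T_p\check\C$.

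By the formula for the curvature of a homogeneous line bundle~\cite[Section~4]{GS}, $\omega_D$ is diagonal in the root spaces. Its eigenvalue at~$\beta$ is a positive multiple of $\langle\beta,\gamma\rangle$ if $\beta$ is non-compact, and a negative multiple if $\beta$ is compact. This gives its rank and its kernel. If $\omega_D\geq0$, a root not orthogonal to~$\gamma$ is non-compact if and only if its degree is odd. These roots generate the root lattice, and both properties are additive modulo two. So the compact roots are exactly those of degree zero, and the isotropy group of~$x_p$ is a maximal compact subgroup.
\end{proof}

\begin{exam}[Quotients by lattices]\label{ex:lattice}
If $\Gamma\subset G$ is a cocompact torsion-free lattice, $\F_D$ induces on the projective manifold $\Gamma\backslash\C$ a regular tame Fuchsian foliation, with $\Sigma=\emptyset$. Such lattices exist for every~$D$. For the ball, this is the complex geodesic foliation of~\cite{DG2}. Non-uniform neat arithmetic lattices give further examples when $\dim D\geq2$: the foliation extends to a smooth projective compactification, $\Sigma$ is the boundary, and \eqref{eq:growth} follows from Mumford's estimates~\cite{Mum}.
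\end{exam}

\begin{exam}[Products and suspensions]\label{ex:product}
Let $D'$ be another bounded symmetric domain, and $\Gamma$ an irreducible cocompact torsion-free lattice in $G\times\Aut(D')$. The minimal disks of the first factor give a tame Fuchsian foliation on $\Gamma\backslash(\C\times D')$, and the projection of~$\Gamma$ to~$G$ is dense. One may also lift any of these foliations to a flat bundle with compact K\"ahler total space.
\end{exam}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\F$ be a tame Fuchsian foliation on a compact connected K\"ahler manifold~$M$, and let $M^*$ be as in Definition~\ref{def:tame}. There exist an irreducible bounded symmetric domain~$D$, a representation $\rho:\pi_1(M^*)\to\Aut(D)$ and a $\rho$-equivariant holomorphic map $\Psi:\widetilde{M^*}\to\C$ such that
\begin{itemize}
\item $\Psi$ maps the leaves of~$\F$ to those of~$\F_D$, by local isometries of their Poincar\'e metrics;
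\item $\Psi$ is a submersion outside a proper analytic subset; and
\item the Zariski closure of the image of~$\rho$ contains~$G$.
\end{itemize}
The generic rank of~$\omega$ is $2m+1$.
\end{thm}

By Example~\ref{ex:product}, $\rho$ need not be discrete and $\Psi$ need not be locally injective. The theorem gives $\dim\C\leq n$. Thus $D$ is the disk if $n=2$, and the disk or the two-dimensional ball if $n=3$. Higher rank first appears for $n=4$, with the Siegel space of genus two.

From now until the end of Section~\ref{sec:period}, $\F$ is a tame Fuchsian foliation.

\section{The curvature of the family of disks}\label{sec:curv}

\subsection{A connection on the unit tangent bundle}

In a chart $(t,z)\in T\times\mathbf{C}$ of the foliated projective structure, the metric of each plaque is the Poincar\'e metric of a round disk of~$\mathbf{P}^1$. Thus $\lambda=4/h_t(z,1)^2$, for a Hermitian form~$h_t$ on~$\mathbf{C}^2$ of determinant~$-1$ that depends analytically on~$t$. The unimodular orthonormal frames of~$h$, up to sign, form a principal $\mathrm{PSL}(2,\mathbf{R})$-bundle $Q\to T$, which is also the unit tangent bundle of the family of disks. The Chern connection of~$h$ is a connection on~$Q$, with curvature of type~$(1,1)$. It does not depend on the chart, because the changes of coordinates act on~$\mathbf{C}^2$ by matrices that are holomorphic in~$t$.

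Let $P\to M^*$ be the unit circle bundle of~$T_\F$. It is locally an open subset of~$Q$, and inherits an infinitesimal action of $\mathfrak{sl}(2,\mathbf{R})$, a connection form~$\vartheta$ and a curvature form~$\Theta$. Write
\[
I=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
A_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
A_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
\[\vartheta=\tfrac12(\alpha I+\theta_1A_1+\theta_2A_2),\qquad \vol=\alpha\wedge\theta_1\wedge\theta_2,\]
with $\theta_1+i\theta_2$ restricting to the unit $(1,0)$-form along the leaves. This form is, up to a constant, the second fundamental form of the holomorphic line bundle spanned by~$(z,1)$, and is thus of type~$(1,0)$. The form~$\alpha$ is the Chern connection of~$T_\F$. The component along~$I$ of the structure equation reads
\[\omega=d\alpha=\theta_1\wedge\theta_2+c,\]
where $\frac12cI$ is the component of~$\Theta$ along~$I$. The $(1,1)$-form~$c$ is defined on~$M^*$ and has $T_\F$ in its kernel. It is semipositive, since $\omega$ is, and its rank is one less than that of~$\omega$.

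Let $\varepsilon$ be the area form of~$\mathbf{R}^2$, and $e_1,e_2$ the standard basis. For $e\in\mathbf{R}^2$, set $\Theta(e)=\varepsilon(e,\Theta e)$, and let $\Theta_j=\Theta(e_j)$. At a point of~$P$, these are real $(1,1)$-forms on $TM/T_\F$, and $c=\Theta_1+\Theta_2$. Right translation by $a\in\mathrm{SL}(2,\mathbf{R})$ preserves~$\vol$ and pulls $\Theta(e)$ back to~$\Theta(ae)$.

\begin{lemma}\label{lem:positive}
For every $e\in\mathbf{R}^2$, we have $0\leq\Theta(e)\leq|e|^2c$.
\end{lemma}

\begin{proof}
In the disk uniformizing a leaf that meets~$M^*$, the preimage of~$\Sigma$ is discrete. Transport the inequality $c\geq0$ by holonomy along paths that avoid it. We obtain $\Theta(ae_1)+\Theta(ae_2)\geq0$ for a dense set of~$a$, and hence for all~$a$. Taking $ae_1=\tau e$ and $ae_2=\tau^{-1}e'$, and letting $\tau\to\infty$, gives $\Theta(e)\geq0$. Finally, $\Theta(e)+\Theta(Ie)=|e|^2c$.
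\end{proof}

\subsection{Integration by parts}

We use two standard facts. There is a smooth function~$w_\Sigma$ on~$M^*$ with $dd^cw_\Sigma\geq-C\eta$ and $w_\Sigma\leq\log\mathrm{dist}(\cdot,\Sigma)$~\cite[Lemma~2.1]{DP}; we take $w_\Sigma=0$ if $\Sigma$ is empty. If $\varpi$ is a closed positive $(1,1)$-current on~$M$ which is smooth on~$M^*$, all the integrals $\int_{M^*}\varpi^k\wedge\eta^{n-k}$ are finite~\cite[Prop.~1.6]{BEGZ}.

\begin{lemma}\label{lem:cutoff}
Let $S$ be a smooth closed positive $(n-1,n-1)$-form of finite mass on an open set $O\subset M$. Let $w$ be a smooth function on~$O$ whose superlevel sets are compact, and such that $(dd^cw+C\eta)\wedge S\geq0$. Then $(dd^cw+C\eta)\wedge S$ has finite integral. Moreover, there are smooth functions $\chi_j:O\to[0,1]$ with compact support, eventually equal to~$1$ on every compact set, for which the integrals $\int d\chi_j\wedge d^c\chi_j\wedge S$ are bounded.
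\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth convex function with $\varphi=0$ on $(-\infty,0]$, $\varphi''>0$ on $[1,2]$, and $\varphi'=1$ on $[3,\infty)$. The function $\varphi(w+j)$ has compact support, so Stokes's theorem gives
\[
\int\varphi'(w+j)(dd^cw+C\eta)\wedge S+\int\varphi''(w+j)\,dw\wedge d^cw\wedge S\leq C\int\eta\wedge S.
\]
Both terms are non-negative. Letting $j\to\infty$ proves the first claim. For the second, take $\chi_j=\chi(w+j)$, where $\chi$ goes from $0$ to~$1$ within~$[1,2]$.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $\mu$ be a smooth semipositive $(1,1)$-form on~$M^*$, with $T_\F$ in its kernel and invariant by the holonomy of~$\F$. Suppose that it is bounded by a closed positive current on~$M$ that is smooth on~$M^*$. Let $\Xi=\Theta_1^a\wedge\Theta_2^b\wedge\mu^l$, with $a\neq b$. If $\vol\wedge\Xi$ is closed, then $\Xi=0$.
\end{lemma}

\begin{proof}
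We may suppose that $k=a+b+l$ is at most $n-1$. Let $\varpi$ be a current as in the statement that bounds both $\omega$ and~$\mu$. Let $\xi$ be the vector field on~$P$ given by~$A_1$. The Lie derivative of $\vol\wedge\Xi$ along~$\xi$ is $2(a-b)\vol\wedge\Xi$. Since this form is closed, Cartan's formula gives
\[(a-b)\,\vol\wedge\Xi=-d(\alpha\wedge\theta_2\wedge\Xi).\]
Take the functions~$\chi_j$ of Lemma~\ref{lem:cutoff} for $O=M^*$, $w=w_\Sigma$ and $S=\varpi^k\wedge\eta^{n-1-k}$. By Stokes's theorem, Lemma~\ref{lem:positive} and the Cauchy--Schwarz inequality,
\begin{align*}
\int_P\chi_j\,\vol\wedge\Xi\wedge\eta^{n-1-k}
&\leq\Big|\int_P\alpha\wedge d\chi_j\wedge\theta_2\wedge\Xi\wedge\eta^{n-1-k}\Big|\\
&\leq C\Big(\int d\chi_j\wedge d^c\chi_j\wedge S\Big)^{1/2}\Big(\int_{\mathrm{supp}\,d\chi_j}\varpi\wedge S\Big)^{1/2}.
\end{align*}
The right-hand side tends to zero. The form $\vol\wedge\Xi\wedge\eta^{n-1-k}$ is non-negative, and vanishes only where $\Xi$ does.
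\end{proof}

\subsection{A normal form for the curvature}

Let $r$ be the maximal rank of~$c$. If $r=0$, then $\Theta=0$ by Lemma~\ref{lem:positive}. The disks then form a flat bundle over~$M^*$ with a holomorphic section, and Theorem~\ref{thm:main} holds with $D$ the disk. We suppose from now on that $r>0$.

Let $M^0\subset M^*$ be the open set where $c$ has rank~$r$. On it, the kernel of~$c$ is that of~$\Theta$, by Lemma~\ref{lem:positive}. The vector fields~$v$ on~$Q$ with $i_v\vartheta=0$ and $i_vd\vartheta=0$ are closed under brackets and preserve~$\vartheta$. Hence $\ker c$ is tangent to a smooth foliation~$\K$ of~$M^0$ with complex leaves, which contains~$\F$, and \emph{the bundle~$Q$ and its connection descend to the local leaf spaces of~$\K$}. Let $\m=TM/T\K$, a real vector bundle of rank~$2r$, and let $J$ be its complex structure.

\begin{prop}\label{prop:normal}
The integer~$r$ is even. At each point of~$P$ above~$M^0$ there are a Hermitian vector space~$W$, with K\"ahler form~$\sigma$, and a complex linear isomorphism $\m\simeq\mathbf{R}^2\otimes_\mathbf{R}W$ for which
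\begin{equation}\label{eq:normal}
\Theta(e)(u\otimes w,u'\otimes w')=\varepsilon(e,u)\,\varepsilon(e,u')\,\sigma(w,w').
\end{equation}
\end{prop}

\begin{proof}
Let $a+b=r$. The differential of $\vol\wedge\Theta_1^a\wedge\Theta_2^b$ is a form of degree $2r+4$ which is a polynomial in the components of $\vartheta$ and~$\Theta$. At each point of~$P$, these components factor through a space of dimension at most $2r+3$. The differential thus vanishes, and Lemma~\ref{lem:weights} gives $\Theta_1^a\wedge\Theta_2^b=0$ unless $a=b$.

Above~$M^0$, let $\nu_1,\ldots,\nu_r$ be the eigenvalues of~$\Theta_1$ with respect to~$c$. We have just shown that the polynomial $\prod_j(\nu_jx+(1-\nu_j)y)$ is a multiple of $(xy)^{r/2}$. So $r$ is even, and each~$\nu_j$ is $0$ or~$1$. Moving along the fiber of~$P$, we see that for every $e=(\cos\phi,\sin\phi)$ the self-adjoint operator that represents~$\Theta(e)$ with respect to~$c$ is a projection. This operator has the form $\frac12(1-b_1\cos2\phi-b_2\sin2\phi)$, so $b_1$ and~$b_2$ are anticommuting self-adjoint involutions. They make~$\m$ a module over the algebra of real $2\times2$ matrices, with $A_j$ acting as~$b_j$. Hence $\m=\mathbf{R}^2\otimes W$, with the product Hermitian structure, and $\Theta(e)$ is represented by the orthogonal projection onto $Ie\otimes W$. This is~\eqref{eq:normal}.
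\end{proof}

The subspaces $\ker\Theta(e)=e\otimes W$ determine the action of the matrices on~$\m$, since the projections generate the matrix algebra. We obtain a subbundle $\s\subset\mathrm{End}(\m)$, identified with the adjoint bundle of~$Q$, and a pseudo-Riemannian metric
\[g=\varepsilon\otimes\sigma.\]
Both depend only on the real form~$\Theta$, and are unchanged by the action of $\mathrm{SL}(2,\mathbf{R})$. They therefore descend to the local leaf spaces of~$\K$. The centralizer of~$\s$ in $\mathfrak{so}(\m,g)$ is $\mathfrak{sp}(W)$, and it contains~$J$. The matrix~$I$ defines a section of~$\s$ over~$M^0$, and
\begin{equation}\label{eq:metrics}
c(x,y)=g(x,Iy),\qquad \langle x,y\rangle:=g(x,IJy)\ \text{ is positive definite}.
\end{equation}
In particular, $c^r$ is a constant multiple of the volume form of~$g$, and is closed. Norms and transposes will refer to~$\langle\cdot,\cdot\rangle$.

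\section{A theorem of the fixed part}\label{sec:fixed}

\subsection{Two variations of Hodge structure}

Let $\nabla$ be the Bott connection of~$\m$ along~$\K$. A section of a tensor power of~$\m$ is \emph{basic} if it is parallel for~$\nabla$, that is, if it comes locally from the leaf space. We identify $\m$ with its dual by means of~$g$. The tensors $I$ and~$J$ are not, in general, basic. For $v$ tangent to~$\K$,
\begin{equation}\label{eq:dI}
\nabla_vI=[\vartheta(v),I]=\theta_2(v)A_1-\theta_1(v)A_2,
\end{equation}
and $\nabla_vJ=0$ if $v$ is tangent to~$\F$, because $\F$ is holomorphic. Moreover,
\begin{equation}\label{eq:holo}
\nabla_{iv}I=I\,\nabla_vI,\qquad\nabla_{iv}J=J\,\nabla_vJ.
\end{equation}
The first equality follows from~\eqref{eq:dI}. The second says that derivation along vectors of type $(0,1)$ preserves~$\m^{0,1}$, and holds because the vector fields of type $(0,1)$ are closed under brackets.

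Let $\mathcal{H}$ be the Hermitian symmetric space of $\mathrm{SL}(2,\mathbf{R})\times\mathrm{Sp}(W)$, the product of a disk and a Siegel space. In a parallel trivialization along a leaf of~$\K$, equations~\eqref{eq:holo} say that $(I,J)$ is a holomorphic map to~$\mathcal{H}$.

Fix a connected component~$M^1$ of~$M^0$, and let $S=c^r\wedge\eta^{n-1-r}$. This closed positive form has finite mass, and its product with a form depends only on the restriction of the latter to the leaves of~$\K$. Let $\kappa_\mathcal{H}$ be the pull-back of an invariant K\"ahler form of~$\mathcal{H}$, a $(1,1)$-form along~$\K$.

\begin{lemma}\label{lem:energy}
Lemma~\ref{lem:cutoff} applies to~$S$ on~$M^1$, and $\int_{M^1}\kappa_\mathcal{H}\wedge S<\infty$.
\end{lemma}

\begin{proof}
Write $c^r\wedge\eta^{n-r}=\psi\eta^n$. The function~$\psi$ is continuous on~$M^*$ and positive exactly on~$M^0$. By~\eqref{eq:growth}, for $N'$ large, the superlevel sets of $w=\log\psi+N'w_\Sigma$ in~$M^1$ are compact.

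Along a leaf of~$\K$, take parallel symplectic coordinates $(x,y)$ on~$W$. The forms of type $(1,0)$ on~$W$ are spanned by the entries of $dx+\tau\,dy$, where $\tau$ is a holomorphic map to the Siegel half-space. Taking these on the two summands of $\m=W\oplus W$, we get a frame of the conormal bundle of the leaf. It is holomorphic in the usual sense, since $\nabla_v\beta=i_v\overline{\partial}\beta$ for a conormal form~$\beta$ of type $(1,0)$ and a vector~$v$ of type~$(0,1)$. The product~$\zeta$ of this frame is a holomorphic section of~$\Omega^r_M$ along the leaf, and $\zeta\wedge\overline{\zeta}$ is a constant multiple of $(\det\mathrm{Im}\,\tau)^2c^r$. Therefore, along the leaf,
\[dd^c\log\psi=dd^c\log|\zeta|_\eta^2-2\,dd^c\log\det\mathrm{Im}\,\tau.\]
The first term on the right is at least~$-C\eta$, where $C$ depends only on the curvature of~$\eta$. The second is the pull-back of the K\"ahler form of the Siegel space. So Lemma~\ref{lem:cutoff} applies to~$w$, and shows that this second term is integrable against~$S$. The other factor of~$\mathcal{H}$ contributes a multiple of $\theta_1\wedge\theta_2\wedge S\leq\omega^{r+1}\wedge\eta^{n-1-r}$, which is integrable too.
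\end{proof}

\begin{thm}\label{thm:fixed}
Let $L$ be a smooth complex line subbundle of a sum of tensor powers of~$\m_\mathbf{C}$ over~$M^1$, invariant by the Bott connection. Then $L$ is annihilated by~$\s$, and by $\nabla_vJ$ for every $v$ tangent to~$\K$.
\end{thm}

\begin{proof}
Let $s$ be a local basic generator of~$L$, and $u=\log|s|^2$. Along a leaf, $u$ is the composition of $(I,J)$ with the function~$F$ that assigns to a point of~$\mathcal{H}$ the logarithm of the corresponding squared norm of~$s$. The geodesics through a point of~$\mathcal{H}$ are given by the symmetric elements $A\in\s\oplus\mathfrak{sp}(W)$, and along them $F$ reads $\log|e^{-\tau A}s|^2$, $\tau\in\mathbf{R}$. Thus $F$ has bounded gradient, and its second derivative at $\tau=0$ is
\[4\,\frac{|As|^2|s|^2-\langle As,s\rangle^2}{|s|^4}\geq0,\]
with equality if and only if $s$ is an eigenvector of~$A$. In particular, $F$ is convex, and $u$ is plurisubharmonic along~$\K$.

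The function~$u$ is well-defined up to a function constant along~$\K$, so $d^cu\wedge S$ and its differential $dd^cu\wedge S$ are globally defined. With the functions~$\chi_j$ provided by Lemma~\ref{lem:energy},
\[
\int\chi_j\,dd^cu\wedge S\leq C\Big(\int d\chi_j\wedge d^c\chi_j\wedge S\Big)^{1/2}\Big(\int_{\mathrm{supp}\,d\chi_j}\kappa_\mathcal{H}\wedge S\Big)^{1/2},
\]
which tends to zero. Hence $u$ is pluriharmonic along~$\K$.

Let $v$ be tangent to~$\K$, and set $Z=\frac12(I+J)$ and $Y=\nabla_vZ$. By~\eqref{eq:holo}, $\nabla_{iv}Z=[Z,Y]$. The Levi form of~$u$ at~$v$ is proportional to the sum of the second derivatives of~$F$ along the geodesics given by $Y$ and~$[Z,Y]$. Both vanish, so $s$ is an eigenvector of the two operators $Y\pm i[Z,Y]$. These are nilpotent, being eigenvectors of~$\ad Z$ for non-zero eigenvalues. Thus $Ys=0$.

For $v$ tangent to~$\F$, this says, by~\eqref{eq:dI}, that $A_1$ and~$A_2$ annihilate~$s$, and they generate~$\s$. For arbitrary~$v$ it then gives $(\nabla_vJ)s=0$.
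\end{proof}

\subsection{Local symmetry}

We extend $\nabla$ to a connection on~$\m$, the pull-back of the Levi-Civita connection of~$g$. Its curvature~$R$ is a basic tensor.

\begin{corollary}\label{cor:basic}
Let $s$ be a basic tensor on~$M^1$. Then $s$ is annihilated by~$\s$, it vanishes if its order is odd, and $\nabla s=0$. The tensor $J\cdot s$, where $J$ acts as a derivation, is also basic.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:fixed} to the line spanned by $1\oplus s$. The tensor~$s$ is annihilated by~$\s$, so it is fixed by $-1\in\mathrm{SL}(2,\mathbf{R})$, and vanishes if its order is odd. If its order is even, $\nabla s$ is basic and of odd order. Finally, $\nabla_v(J\cdot s)=(\nabla_vJ)\cdot s=0$ for $v$ tangent to~$\K$.
\end{proof}

In particular, $\nabla R=0$: \emph{the metric~$g$ is locally symmetric}. The orthogonal projection of $\mathrm{End}(\m)$ onto~$\s$ for the trace form is basic, so $\s$ is parallel. The connections that $\nabla$ and~$\vartheta$ induce on~$\s$ differ by a basic section of $\m^*\otimes\s$, which has odd order. They therefore coincide, and
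\[R=\Theta+R',\qquad R'(x,y)\in\mathfrak{sp}(W).\]
Let $\h$ be the span of the values of~$R'$. The values of~$R$ span a Lie algebra, the holonomy algebra. It is normalized by~$\s$, which annihilates~$R$, and it projects onto~$\s$. It therefore contains~$\s$, and equals $\s\oplus\h$.

\begin{rmk}
The local leaf spaces of~$\K$ are thus para-quaternionic K\"ahler locally symmetric spaces. These have been classified~\cite{AC}, but we will not need the classification.
\end{rmk}

\begin{lemma}\label{lem:J}
We have $J\cdot R=0$, and equations~\eqref{eq:holo} hold for every $v\in TM^1$.
\end{lemma}

\begin{proof}
At a given point, let $\mathfrak{a}\subset\mathfrak{sp}(W)$ be the annihilator of the values of all basic tensors. By Corollary~\ref{cor:basic}, it contains~$\h$ and is normalized by~$J$. It is then stable under conjugation by $J=\exp(\pi J/2)$, that is, under transposition. So $\mathfrak{a}$ is reductive, and its complexified center consists of semisimple elements. The semisimple derivation~$\ad J$ is trivial on this center, since its eigenvectors for non-zero eigenvalues are nilpotent, and it is inner on $[\mathfrak{a},\mathfrak{a}]$. Hence $J=J_0+J_1$, where $J_1\in\mathfrak{a}$ and $J_0$ commutes with $\s\oplus\mathfrak{a}$. By definition, $J_1\cdot R=0$. By the symmetry of the curvature tensor, $R$ belongs to $(\s\oplus\h)\otimes(\s\oplus\h)$, so $J_0\cdot R=0$ as well.

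Formula~\eqref{eq:dI} now holds for all~$v$, and gives the first equation of~\eqref{eq:holo}. For the second, let $v$ be of type~$(0,1)$, and let $\beta(v):\m^{0,1}\to\m^{1,0}$ be the component of~$\nabla_v$. We must show that $\beta=0$. The map $\beta(v)$ is a multiple of the restriction of~$\nabla_vJ$, so it acts only on the factor~$W$. It vanishes for $v$ tangent to~$\K$, so it depends only on the image of~$v$ in~$\m^{0,1}$. Since $\nabla$ has no torsion and the complex structure of~$M$ is integrable, $\beta(x)y=\beta(y)x$ for $x,y\in\m^{0,1}$. For $x=e_1\otimes w$ and $y=e_2\otimes w'$, one side belongs to $e_2\otimes W_\mathbf{C}$ and the other to $e_1\otimes W_\mathbf{C}$. Both vanish, and so does~$\beta$.
\end{proof}

\section{The period map}\label{sec:period}

\subsection{Its construction}

Over~$M^1$, consider the bundle of Lie algebras associated to the locally symmetric metric~$g$,
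\[\g=\s\oplus\h\oplus\m,\qquad[A,x]=Ax,\quad[x,y]=-R(x,y)\quad(A\in\s\oplus\h,\ x,y\in\m).\]
If $\pi:TM\to\m$ is the projection, $\widehat\nabla=\nabla+\ad\,\pi$ is a flat connection on~$\g$ that preserves the bracket. By Lemma~\ref{lem:J}, $Z=\frac12(I+J)$ acts on~$\g$ as a derivation.

\begin{prop}\label{prop:hermitian}
The fibers of~$\g$ are isomorphic to the Lie algebra of the automorphism group of an irreducible bounded symmetric domain~$D$. In a flat trivialization, $Z$ is a holomorphic map to~$D$ that sends the leaves of~$\F$ to minimal disks by local isometries. For this domain, $r=2m$.
\end{prop}

\begin{proof}
The derivation~$Z$ is semisimple, with eigenvalues $0$ and~$\pm i$. The involution $\iota=\exp(\pi Z)$ acts on~$\m$ as~$IJ$, and on $\s\oplus\h$ as $A\mapsto-{}^tA$. Let $B$ be the Killing form, for which $\s$, $\h$ and~$\m$ are mutually orthogonal. For $A\in\s\oplus\h$, the operators $\ad A$ and $\ad\,{}^tA$ on~$\g$ are transposes of each other, so $B(A,\iota A)<0$ if $A\neq0$. Let $k=-\frac12B(I,I)>0$. For $x,y\in\m$, by~\eqref{eq:metrics},
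\[B(Ix,y)=B(I,[x,y])=-B(I,\Theta(x,y))=k\,c(x,y)=-k\,g(Ix,y).\]
Thus $B=-kg$ on~$\m$, and $B(x,\iota x)=-k\langle x,x\rangle$. We conclude that $\g$ is semisimple and that $\iota$ is a Cartan involution. The derivation~$Z$ is therefore inner, and its conjugacy class is a Hermitian symmetric space~$D$ of non-compact type.

The ideal generated by~$\s$ contains~$\m$, and is thus~$\g$. So $\s$ projects non-trivially to every simple factor of~$\g_\mathbf{C}$. Since $\g_\mathbf{C}$ contains a single copy of the adjoint representation of~$\s$, it is simple, and $D$ is irreducible. The largest eigenvalue of $\ad A_1$ is~$2$, and its eigenspace is a line in~$\s$, which must be the root space of the highest root. Hence the non-zero nilpotent elements of~$\s_\mathbf{C}$ are long root vectors.

The derivative of~$Z$ is
\[\widehat\nabla_vZ=\tfrac12(\nabla_vI+\nabla_vJ)-Z\pi(v).\]
By Lemma~\ref{lem:J} and the identity $ZJ=Z^2$ on~$\m$, we have $\widehat\nabla_{iv}Z=[Z,\widehat\nabla_vZ]$, so $Z$ is holomorphic. Along a leaf of~$\F$, both $\s$ and~$J$ are parallel, and $I$ is the developing map of the hyperbolic metric. The leaf is thus mapped by a local isometry to a totally geodesic disk, an orbit of~$\s$, which is tangent to a long root vector and hence minimal. Our decomposition of~$\g$ is then~\eqref{eq:decomp}, and $2r=\dim\m=4m$.
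\end{proof}

We keep this domain~$D$ for the rest of the proof. A \emph{period map} on a connected open subset of~$M^*$ is a holomorphic map~$\Psi$ to~$\C$ that sends leaves to leaves by local isometries, and whose image is Zariski dense in~$\check\C$. It is determined by its projection~$\Phi$ to~$D$, as $\Psi=d\Phi(T_\F)$.

\begin{lemma}\label{lem:dense}
The Zariski closure of the monodromy group of~$\widehat\nabla$ contains~$G$. The local branches of $dZ(T_\F)$ are period maps.
\end{lemma}

\begin{proof}
By Chevalley's theorem, this closure is the stabilizer of a line in a sum of tensor powers of~$\g_\mathbf{C}$. The line defines a $\widehat\nabla$-parallel line bundle on~$M^1$. Along~$\K$, the connection~$\widehat\nabla$ is the Bott connection of $\g\subset\m^{\otimes2}\oplus\m$, so Theorem~\ref{thm:fixed} applies. The Lie algebra of the closure, which is a parallel subbundle of~$\g_\mathbf{C}$, thus contains~$\s$. Since $\widehat\nabla_vI=\nabla_vI-I\pi(v)$, it also contains~$\m$, and equals~$\g_\mathbf{C}$.

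The Zariski closure of the image of~$\widetilde{M^1}$ in~$\check\C$ is invariant under the monodromy, and hence under~$G_\mathbf{C}$. It is therefore~$\check\C$. By the identity principle, the same holds for every non-empty open subset of~$\widetilde{M^1}$.
\end{proof}

\subsection{Its extension}

Up to this point, we have only used that $\lambda$ is smooth. We now use its analyticity. Every point of~$M^*$ has a neighborhood~$U$, a ball in a foliated chart, such that $\lambda$ is the restriction to the diagonal of a nowhere vanishing function $\lambda(x,\overline{y})$ on $U\times U$, holomorphic in $(x,\overline{y})$.

\begin{prop}\label{prop:extend}
Every period map defined on an open subset of such a ball~$U$ extends to a period map on~$U$. Two period maps on~$U$ differ by an element of~$\Aut(D)$.
\end{prop}

\begin{proof}
Let $\Psi$ be a period map on $U_1\subset U$. Polarizing the equality of the Poincar\'e metrics, we find that $\lambda(x,\overline{y})\,dz\,d\overline{w}$ is the pull-back of~$\Lambda$ by $\Psi\times\Psi$. For $y,y'\in U_1$, the quotient $\Lambda(\cdot,\Psi(y))/\Lambda(\cdot,\Psi(y'))$, evaluated on the vectors $d\Psi(\partial/\partial z)$, is a rational function~$F_{y,y'}$ on~$\check\C$, and
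\begin{equation}\label{eq:ratio}
F_{y,y'}\circ\Psi=\lambda(\cdot,\overline{y})/\lambda(\cdot,\overline{y'}).
\end{equation}

We first extend $\Psi$ meromorphically. Let $y$ and~$y'$ range over a countable dense subset of~$U_1$, whose image is Zariski dense. If all the $F_{y,y'}$ are defined and agree at $p$ and~$p'$, then $\Lambda(p,\cdot)$ and $\Lambda(p',\cdot)$ are proportional, and $p=p'$ by Lemma~\ref{lem:separate}. These functions thus separate the points outside a countable union of hypersurfaces, and so they generate the field of rational functions of~$\check\C$. The right-hand side of~\eqref{eq:ratio} is holomorphic on~$U$. Since its image is Zariski dense, $\Psi$ extends to a meromorphic map from~$U$ to~$\check\C$.

We next show that this extension is a holomorphic map to~$\C$. Let $U'\subset U$ be the set where it is holomorphic and its projection~$\Phi$ to~$\check D$ is an immersion along~$\F$. This is the complement of a proper analytic subset, and is connected. On~$U'$, the map~$\Psi$ still sends leaves to leaves and pulls $\Lambda(p,p)$ back to $\lambda|dz|^2$. The non-open orbits of~$\check\C$ form a real-algebraic subset disjoint from~$\C$. So, for $x$ in a dense open subset of~$U'$, the point~$\Psi(x)$ lies in an open orbit and $\omega=\Psi^*\omega_D$ has $r+1=2m+1$ positive eigenvalues at~$x$. By Lemma~\ref{lem:orbits}, $\omega_D$ is then semipositive at~$\Psi(x)$, and $\Phi(x)\in D\cup D^-$.

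Hence $U'$ is the union of the closures of $\Phi^{-1}(D)$ and $\Phi^{-1}(D^-)$. In a flow box of~$U'$, each of these two open sets is a union of plaques, because $\lambda$ is finite while $\Lambda$ is infinite on the boundary of a minimal disk. The same then holds for their closures. A common point would give a holomorphic curve in $\overline{D}\cap\overline{D^-}$, so there is none. By connectedness, $\Phi(U')\subset\overline{D}$. In the realization of~$D$ as a bounded convex domain, $\Phi$ extends holomorphically to~$U$, and $\Phi(U)\subset D$ by the maximum principle. By continuity, $\Phi$ is isometric along the leaves on all of~$U$. Thus $\Psi=d\Phi(T_\F)$ is a period map on~$U$.

Finally, let $\Psi'$ be another period map on~$U$. By~\eqref{eq:ratio}, $\Psi$ and~$\Psi'$ identify the function field of~$\check\C$ with the same field of meromorphic functions on~$U$. So $\Psi'=f\circ\Psi$ for a birational map~$f$ of~$\check\C$. For $y_0\in U$, the function
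\[\frac{\lambda(x,\overline{y})\,\lambda(y_0,\overline{y_0})}{\lambda(x,\overline{y_0})\,\lambda(y_0,\overline{y})}\]
is the pull-back, by both period maps, of the analogous quotient of values of~$\Lambda$. By Zariski density, $\Lambda(f(p),f(q))$ and $\Lambda(p,q)$ agree up to factors that depend on only one of the variables. Compare the components of their polar divisors that dominate both factors. By Lemma~\ref{lem:separate}, for rational lifts to~$V$,
\[H(x_{f(p)},x_{f(q)})=a(p)\,\overline{b(q)}\,H(x_p,x_q)\]
for some rational functions $a$ and~$b$. Giving to~$q$ values for which the $x_{f(q)}$ form a basis of~$V$, we find that $x_{f(p)}=a(p)Ax_p$ for a linear map~$A$. This map is invertible and preserves~$\check D$, since $f$ is dominant. By the same identity and the Hermitian symmetry of~$H$, it preserves~$H$ up to a constant. It sends a point of~$D$ into~$D$, and so preserves~$D$. Then $\Phi'=A\Phi$ and $\Psi'=A\Psi$.
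\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The manifold~$M^*$ is connected. By Lemma~\ref{lem:dense} and Proposition~\ref{prop:extend}, the germs of period maps form a locally constant sheaf on it, on whose stalks $\Aut(D)$ acts simply transitively. This gives $\rho$ and~$\Psi$. The image of~$\rho$ contains the monodromy group of Lemma~\ref{lem:dense}, so its Zariski closure contains~$G$. The generic rank of~$\omega$ is $r+1=2m+1$. It remains to prove that $\Psi$ is generically a submersion.

By~\eqref{eq:decomp}, $T\C=\mathcal{D}\oplus\mathcal{N}$, where $\mathcal{D}$ is the image of $\s\oplus\m$ and $\mathcal{N}=\ker\omega_D$ is that of~$\h$. The distribution~$\mathcal{D}$ has complex rank $r+1$, and is bracket-generating. Let $\mu$ be the invariant semipositive $(1,1)$-form on~$\C$ given by the squared Killing norm of the component of~$dZ$ in~$\h$. Its kernel is~$\mathcal{D}$, and $\mu\leq C\kappa$. Since the derivative of~$I$ takes values in $[\g,\s]=\s\oplus\m$, this component is also that of~$\frac12dJ$. Both $J$ and~$\h$ are constant along~$\F_D$, so $\mu$ is invariant by holonomy.

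We denote by the same letters the forms that $\mu$ and~$\kappa$ induce on~$M^*$. On a modification of~$M$ in which $\Sigma$ becomes a normal crossing divisor, the Schwarz lemma bounds~$\kappa$ by a multiple of the Poincar\'e metric of the punctured polydisks. So $\kappa$ has finite mass and, by the Skoda--El Mir theorem, extends as a closed positive current to~$M$. Thus $\mu$ satisfies the hypotheses of Lemma~\ref{lem:weights}.

Let $k+1$ be the generic rank of~$\Psi$. The construction of~$\vartheta$ is natural, so the forms $\vol\wedge\Theta_1^a\wedge\Theta_2^b\wedge\mu^{k-a-b}$ are locally pulled back from the unit tangent bundle of~$\F_D$. They have degree $2k+3$, and the map has real rank at most $2k+3$, so they are closed. By Lemma~\ref{lem:weights}, they vanish if $a\neq b$. In particular,
\begin{equation}\label{eq:odd}
c^j\wedge\mu^{k-j}=0\qquad\text{for odd }j\leq k.
\end{equation}

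At a generic point, $c$ and~$\mu$ are semipositive forms without common kernel on the $k$-dimensional space $d\Psi(TM)/T_{\F_D}$, and $c$ has rank~$r$. Let $r'\leq r$ be the dimension of the kernel of~$\mu$ on this space. Diagonalizing both forms, we see that $c^j\wedge\mu^{k-j}\neq0$ whenever $r'\leq j\leq r$. By~\eqref{eq:odd}, $r'=r$, so $d\Psi(TM)$ contains~$\mathcal{D}$. Near a generic point, the image of~$\Psi$ is thus a submanifold to which $\mathcal{D}$ is tangent. Since $\mathcal{D}$ is bracket-generating, this submanifold is open. The theorem is proved.\qed

\section{Regular foliations}

Let now $\F$ be a regular foliation on~$M$, endowed with an arbitrary foliated projective structure. Its \emph{graph}~\cite[Section~5]{DG1} consists of the bundle $\mathbf{P}(J^1T_\F)\to M$, a foliation~$\mathcal{G}$ that lifts~$\F$, and a section. Above a chart~$(t,z)$, the bundle is trivial, with fiber coordinate $w\in\mathbf{P}^1$; the leaves of~$\mathcal{G}$ are the levels of~$(t,w)$, and the section is $w=z$. Along a leaf of~$\F$, the foliation~$\mathcal{G}$ trivializes the bundle, and the section becomes the developing map.

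\begin{defi}
The structure has an \emph{analytic natural boundary} if $\mathcal{G}$ leaves invariant a non-empty compact real-analytic submanifold of real codimension one, transverse to the fibers and disjoint from the section.
\end{defi}

This is the case if the images of the developing maps are bounded by smooth curves that vary real-analytically. The definition does not require these curves to be connected, nor the developing maps to be injective.

\begin{thm}\label{thm:regular}
For a foliated projective structure along a regular foliation~$\F$ on a compact connected K\"ahler manifold~$M$, the following are equivalent:
\begin{enumerate}
\item it has an analytic natural boundary;
\item all the leaves are hyperbolic, the structure is given by their uniformizations, and the Poincar\'e metric is real-analytic on~$M$;
\item there are an irreducible bounded symmetric domain~$D$ and a holomorphic map $\Psi:\widetilde{M}\to\C$, equivariant under a representation of~$\pi_1(M)$ in~$\Aut(D)$, that restricts to each leaf as a developing map onto a leaf of~$\F_D$.
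\end{enumerate}
In this case, $\Psi$ may be chosen generically submersive, with Zariski dense monodromy, and $K_\F$ has numerical dimension $2m+1$.
\end{thm}

\begin{proof}
Theorem~\ref{thm:main}, with $\Sigma=\emptyset$, shows that (2) implies~(3) and the last sentence. Pulling back the boundaries of the minimal disks shows that (3) implies~(1). Let us prove that (1) implies~(2).

The invariant hypersurface is a smooth bundle over~$M$. Fix round metrics on the fibers of $\mathbf{P}(J^1T_\F)$, varying smoothly, and trivialize the bundle by means of~$\mathcal{G}$ along the universal covering~$\widetilde{L}$ of a leaf. The hypersurface becomes a fixed finite union $S_0\subset\mathbf{P}^1$ of disjoint smooth Jordan curves. The developing map~$\delta$ takes values in a component~$\Omega$ of its complement, and each $x\in\widetilde{L}$ gives a round metric~$h_x$ on~$\mathbf{P}^1$. By the compactness of~$M$, the triples $(S_0,h_x,\delta(x))$ belong, up to isometry, to a family that is compact in the smooth topology.

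In particular, $S_0$ contains three points whose mutual $h_x$-distances are bounded below, so the Poincar\'e metric of~$\Omega$ dominates a fixed multiple of~$h_x$. The metric on~$\widetilde{L}$ that equals $\delta^*h_x$ at each~$x$ comes from a Hermitian metric on~$T_\F$, and is complete. The pull-back of the Poincar\'e metric is then complete too, and $\delta$ is a covering of~$\Omega$.

We may therefore choose points~$x_j$ such that $\delta(x_j)$ tends to a point of~$S_0$. Let $a_j$ be M\"obius transformations carrying~$h_{x_j}$ to the standard metric. They diverge, because $a_j(\delta(x_j))$ stays away from~$a_j(S_0)$. After passing to a subsequence, $a_j(S_0)$ converges smoothly to a compact one-dimensional manifold~$S_\infty$, and $a_j$ is, up to convergent sequences of rotations on both sides, a homothety of~$\mathbf{C}$ whose ratio tends to infinity. The limit in~$\mathbf{C}$ of such enlargements of a smooth compact curve is empty or a straight line. Hence $S_\infty$ is a circle, and $S_0$ is connected.

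The inversive length $\int|dk/ds|^{1/2}ds$ of a closed curve with geodesic curvature~$k$ is invariant under M\"obius transformations, and continuous in the $C^3$ topology. That of~$S_0$ thus equals that of~$S_\infty$, which is zero. So $S_0$ is a circle, and $\delta$ is a biholomorphism onto a round disk. These disks vary real-analytically, and so do their Poincar\'e metrics.
\end{proof}

In particular, a regular foliation has at most one foliated projective structure with an analytic natural boundary. Its existence restricts the ambient manifold:

\begin{corollary}\label{cor:unif}
Let $M$ be a compact connected K\"ahler manifold with a regular foliation that supports a foliated projective structure with an analytic natural boundary. Then $\pi_1(M)$ contains a non-abelian free group. If, moreover, every leaf is Zariski dense, and no holomorphic foliation of positive dimension is tangent to~$\ker\omega$, then $(M,\F)$ is the quotient of $(\C,\F_D)$ by a cocompact lattice of~$\Aut(D)$.
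\end{corollary}

\begin{proof}
The first assertion follows from the Zariski density of the monodromy and the Tits alternative. For the second, observe that the set where $\Psi$ is not a submersion gives a proper invariant analytic subset of~$M$, which must be empty. The fibers of~$\Psi$ define a holomorphic foliation tangent to~$\ker\omega$, so they are discrete, and $\Psi$ is a local biholomorphism. The pull-back of an invariant metric on~$\C$ is complete, because $M$ is compact, so $\Psi$ is a covering. Since $\C$ is simply connected, $\Psi$ is an isomorphism.
\end{proof}

\end{document}
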